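\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\g}{\gamma}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\s}{\sigma}
\newcommand{\vp}{\varphi}
\newcommand{\Var}{\operatorname{Var}}

\begin{document}

\begin{center}
{\Large\bf Dynamical scaling in a planar system of coagulating particles with mass-dependent diffusion}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We study mass-bearing random walks on $\Z^2$ that coagulate on contact, a particle of mass $m$ jumping at rate $m^{-\g}$. No kinetic limit is taken: the system is fixed and time tends to infinity. For every $\g\in(0,1)$, we prove that the density of particles is asymptotic to an identified multiple of $(\log t/t)^{1/(1+\g)}$, and that the rescaled mass distribution converges to the self-similar solution of Smoluchowski's equation with kernel $m^{-\g}+m'^{-\g}$.
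\end{abstract}

\section{Introduction}

When the particles of a colloid stick together on contact, they become fewer, heavier and slower. Smoluchowski \cite{Sm} proposed a closed equation for the distribution of their masses, in which two particles combine at a rate proportional to the sum of their diffusivities. Much of the use made of his theory concerns late times. The distribution is then expected to keep a fixed shape while the typical mass grows. This is the dynamical scaling hypothesis \cite{FW,vDE}.

The equation has been derived from moving particles in the kinetic limit. This was done for constant diffusivity in \cite{LN,Sz}, and for mass-dependent diffusivity $D(m)$ by Hammond and Rezakhanlou \cite{HR3,HR2}. In the plane, they take about $|\log\epsilon|$ Brownian particles with interaction range $\epsilon$. They obtain a kernel that tends to $2\pi(D(m)+D(m'))$ as the reaction becomes instantaneous. A theorem of this kind follows each particle through a bounded number of collisions. It does not say whether Smoluchowski's theory describes a given system as $t\to\infty$. We show here that it does, for the lattice counterpart of the planar model.

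We now describe this model, which is the particle coalescence model of Kang and Redner \cite{KR}. Fix $\g\in(0,1)$ and put $D(m)=m^{-\g}$. At time zero, each site of $\Z^2$ holds one particle of unit mass. A particle of mass $m$ jumps to each of its four neighbours at rate $D(m)$. If the new site is occupied, the two particles merge and their masses add. We write $\eta_t(x)$ for the mass at $x$ at time $t$. The relevant scales are
\begin{equation}\label{scales}
N(t)=\frac{\log t}{4\pi(1+\g)},\qquad \s(t)=\Big(\frac t{N(t)}\Big)^{1/(1+\g)},\qquad \ell(t)=\sqrt{N(t)\s(t)} .
\end{equation}
Here $\s$ is the typical mass, and $\ell^2=tD(\s)$, so that $\ell$ is the typical displacement. A square of side $\ell$ holds about $N$ particles, and $N\sim\frac1{2\pi}\log\ell$. The system thus finds its own way into the regime of \cite{HR2}, with $\epsilon=1/\ell$.

For a finite signed measure $g$ on $(0,\infty)$, set
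\[
h_\la(m)=1-e^{-\la m},\qquad u_g(\la)=\langle h_\la,g\rangle,\qquad v_g(\la)=\langle Dh_\la,g\rangle .
\]
Let $\beta(m,m')=D(m)+D(m')$ and $\tilde\vp(m,m')=\vp(m+m')-\vp(m)-\vp(m')$. The coagulation operator is the symmetric bilinear map given by
\begin{equation}\label{Q}
\langle\vp,Q(f,g)\rangle=\tfrac12\iint\beta\tilde\vp\,df\,dg,\qquad\text{so that}\qquad u_{Q(f,g)}=-\tfrac12(u_fv_g+u_gv_f).
\end{equation}
Smoluchowski's equation is $\partial_t\nu=Q(\nu,\nu)$, that is, $\partial_tu_\nu=-u_\nu v_\nu$. A measure $\Phi$ is the profile of a self-similar solution, with mass scale $t^{1/(1+\g)}$, when
\begin{equation}\label{profile}
u_\Phi-\la u_\Phi'=(1+\g)\,u_\Phi v_\Phi .
\end{equation}

Our main theorem is the following.

\begin{theorem}\label{main}
Let $0<\g<1$. Exactly one finite measure $\Phi$ on $(0,\infty)$ satisfies \eqref{profile} and $\int m\,\Phi(dm)=1$. Let $\psi\in C_c(\R^2)$, and let $\vp$ be continuous on $(0,\infty)$ with $|\vp(m)|\le C(1+m)$. Then
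\[
\lim_{t\to\infty}\E\bigg|\frac1{N(t)}\sum_{x:\,\eta_t(x)>0}\psi\Big(\frac x{\ell(t)}\Big)\vp\Big(\frac{\eta_t(x)}{\s(t)}\Big)-\int\psi\,dx\int\vp\,d\Phi\bigg|=0 .
\]
\end{theorem}

Taking expectations and using translation invariance gives:

\begin{cor}
Let $c_\g=\Phi((0,\infty))$. As $t\to\infty$,
\[
\P(\eta_t(0)>0)\sim c_\g\Big(\frac{\log t}{4\pi(1+\g)\,t}\Big)^{1/(1+\g)},
\]
and the law of $\eta_t(0)/\s(t)$, given that $\eta_t(0)>0$, converges to $\Phi/c_\g$.
\end{cor}

\noindent{\bf Remarks.}
\begin{itemize}
\item The theorem has no small parameter. It covers the Stokes--Einstein exponent $\g=1/3$, and the exponent $\g=1/2$ of discs whose diffusivity is inversely proportional to their radius.
\item The case $\g=0$ is that of coalescing random walks. There the density asymptotics and the exponential mass law are due to Bramson and Griffeath \cite{BG}, who built on \cite{Sa}. Rate equation methods were developed in \cite{BK} for dimensions three and higher, and in \cite{LTZ} for the plane. These works rely on duality or on correlation inequalities that are not available when the speed depends on the mass. For such models, dynamical scaling was studied by scaling arguments and simulation in \cite{KR,ZMM}.
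\item For Smoluchowski's equation itself, profiles were constructed in \cite{EMR,FL}. Convergence to them was proved for the solvable kernels in \cite{MP}, and for bounded perturbations of the constant kernel in \cite{CT}; see also \cite{La} on uniqueness. Our kernel is not covered by these convergence and uniqueness results, and we prove what we need in Section \ref{s5}.
\item We do not treat $\g\ge1$ or the Brownian version of the model.
\end{itemize}

The main difficulty is to prove that the system stays spatially homogeneous. Each doubling of time is one unit of kinetic time, and during it, noise of relative size $N^{-1/2}$ enters the system. Since $N$ is only a logarithm, this noise has ample time to grow. Regions of excess mass hold slower particles, so an instability is conceivable. What rules it out is the next inequality. For signed measures with compact support in $(0,\infty)$, define
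\begin{equation}\label{norm}
(g,g')=\iint\frac{mm'}{(m+m')^\g}\,g(dm)g'(dm')=\int_0^\infty u_g'\,u_{g'}'\,\omega\,d\la,\qquad\omega(\la)=\frac{\la^{\g-1}}{\Gamma(\g)},
\end{equation}
and $\|g\|^2=(g,g)$.

\begin{prop}\label{diss}
For all such measures $g$ and $f$ with $f\ge0$, we have $(g,Dg)\ge0$ and $(g,Q(f,g))\le0$.
\end{prop}

Why does this help? It says that the coagulation-diffusion equation $\partial_tf=\Delta Df+Q(f,f)$ is a contraction for the norm $(\int\|f(x)\|^2dx)^{1/2}$. Suppose that the solution is altered completely, at a time when the typical mass is $s$, on a region of the corresponding diffusive area $s$. The alteration has norm of order $s^{(1-\g)/2}$. So when $\g<1$, local damage done at an early scale is small at later scales. We shall show that the damage from distinct regions adds up in mean square, and deduce that the empirical densities have small variance. Bounding a variance by the sensitivity to local resampling is an idea that we take from quantitative homogenization \cite{GO}.

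Section \ref{s2} bounds the masses and the range over which particles influence each other. Section \ref{s3} proves a quantitative Stosszahlansatz by the corrector method of \cite{HR3,HR2}. Section \ref{s4} bounds the variance and proves Theorem \ref{main}. Section \ref{s5}, which is independent of Sections \ref{s2}--\ref{s4}, proves Proposition \ref{diss} and a uniqueness theorem.

\section{Bounding the masses and the range of influence}\label{s2}

We construct the process from independent rate-one Poisson processes of arrows on the directed edges. Each arrow has a uniform mark in $[0,1]$, and a particle of mass $m$ follows it if the mark is at most $D(m)$. A jump to an occupied site may be regarded as a \emph{step}, followed at once by the \emph{fusion} of two particles at one site.

The unit of mass that starts at $a$ is called \emph{tag} $a$. The particle containing it has position $X_a(t)$ and mass $m_a(t)$. Its \emph{clock} is $A_a(t)=\int_0^tD(m_a(r))dr$. Let $\Delta$ be the lattice Laplacian. Then $X_a$ is the walk with generator $\Delta$, run with the clock $A_a$. Until two tags meet, their difference is such a walk run with the sum of their clocks.

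We use \eqref{scales} for $t\ge t_0$, where $N(t_0)=2$, and keep the scales constant for $t\le t_0$. In this section $N,\s,\ell$ are evaluated at $t$ unless otherwise indicated. An event that depends on $t$ and a parameter $K$ is \emph{rare} if, for all $\kappa,q>0$, its probability is at most $C_{\kappa,q}K^{-q}$ whenever $K\ge N^\kappa$. A union of $K^C$ or $N^C$ uniformly rare events is rare. We write $X\prec Y$, for deterministic $Y$, if $\{|X|>KY\}$ is rare. Equivalently, $\|X\|_q\le C_{\kappa,q}N^\kappa Y$ for all $\kappa$ and $q$.

The following facts about the walk $Y$ with generator $\Delta$, and its kernel $p_\tau$, are standard (see \cite{LL}):
\begin{equation}\label{rw}
p_\tau(x)\le\frac C{1+\tau}\Big(1+\frac{|x|^2}{1+\tau}\Big)^{-2},\qquad\P\Big(\sup_{r\le\tau}|Y_r-Y_0|\ge d\Big)\le Ce^{-cd/\sqrt{1+\tau}} .
\end{equation}
We also use the local limit theorem and the bounds $\|\nabla p_\tau\|_1\le C\tau^{-1/2}$ and $\|\Delta p_\tau\|_1\le C/\tau$. From distance at most $d$, where $d\ge1$, the walk hits the origin by time $d^2$ with probability at least $c/\log(2+d)$.

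Let $\mathfrak a(x)=\frac1{2\pi}\log|x|+c+O(|x|^{-2})$ be the potential kernel, so that $\Delta\mathfrak a=\one_{\{0\}}$. Let $\chi$ be a smooth cutoff that equals one on the ball $B_1$ and vanishes off $B_2$. For $R\ge2$ and a large constant $C_0$, put $G_R(x)=\chi(x/R)(\frac1{2\pi}\log R+C_0-\mathfrak a(x))$. Then $G_R\ge0$, and on $B_{3R}$,
\begin{equation}\label{G}
\begin{gathered}
G_R(x)=\frac1{2\pi}\log\frac R{1+|x|}+O(1),\qquad|\nabla G_R(x)|\le\frac C{1+|x|},\\
\Delta G_R(x)=-\one_{\{0\}}(x)+R^{-2}\zeta(x/R)+O(R^{-3}).
\end{gathered}
\end{equation}
Here $\zeta$ is a fixed smooth function, supported in $\{1\le|x|\le2\}$, with $\int\zeta=1$. Suppose that two tags are at distance at least $d$ at a stopping time. Optional stopping for $G_R$ gives
\begin{equation}\label{two}
\P(\text{they meet before their clocks advance by }R^2\text{ in total})\le C\,\frac{\log(2+R/d)}{\log R}.
\end{equation}

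\subsection{Lemmas bounding the mass from below}

Let $S$ be a lattice square of side $R\ge\ell$, and $3S$ the concentric square of side $3R$. A tag $a\in S$ is \emph{at home} until it first leaves $3S$. Set
\[
H_S=\int_0^{2t}\sum_{a\in S\text{ at home}}D(m_a(r))\,dr .
\]
The first lemma localizes the pairing argument of \cite{BG}.

\begin{lemma}\label{home}
For every $q$, we have $\|H_S\|_q\le C_qR^2\ell^2N^{-1}\log R$. This remains true if, at a fixed time, one particle is erased and its tags cease to be at home.
\end{lemma}

\begin{proof}
Call a particle active if it has mass at most $M$ and contains a tag at home. The number $n_M(r)$ of active particles is nonincreasing. Suppose that it exceeds $n\ge2$. Divide $3S$ into at most $n/2$ cells of diameter at most $CR/\sqrt n$. We can then form $n/4$ disjoint pairs of active particles, each pair within one cell. While both members of a pair are active, their clocks run at rate at least $D(M)$. So in time $CR^2/(nD(M))$, with probability at least $c/\log R$, they merge or one of them ceases to be active. The mean decrease of $n_M$ in this time is therefore at least $cn/\log R$.

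It follows that, from any state, the mean time for $n_M$ to fall from $2n$ to $n$ is at most $CR^2\log R/(nD(M))$. By the Markov property, the same bound holds in each $L^q$. Summing over dyadic $n$ gives
\[
\|n_M(r)\|_q\le C_q\Big(1+\frac{R^2\log R}{rD(M)}\Big).
\]
Take $M=\s(r)$. Since $mD(m)$ is increasing, the integrand of $H_S$ is at most $R^2D(M)+MD(M)n_M(r)$. Its $L^q$ norm is at most $C_qR^2D(\s(r))\log R/N(r)$. It remains to integrate in $r$.
\end{proof}

A tag that leaves home has moved by at least $R$. By the lemma and translation invariance,
\begin{equation}\label{crude}
\P\Big(\sup_{r\le2t}|X_0(r)|>3R\Big)\le C(\ell/R)^2N^{-1}\log R .
\end{equation}

\begin{lemma}\label{free}
Fix $t'\in[t,2t]$. The following event is rare: $m_0(t')\le\s$, and there is an interval $[t',t'']\subset[t,2t]$ in which tag $0$ takes part in no merger while its clock advances by $K\ell^2$.
\end{lemma}

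\begin{proof}
If $m_0(t')\le\s$, erase the particle containing tag $0$ at time $t'$, and let it continue as an independent walk $Y$ at rate $D(m_0(t'))$. Until $Y$ meets another particle, this reproduces the true dynamics. We show that the remaining particles form an effective set of traps.

\emph{Step 1: good squares.} Let $R=\lceil K^{1/8}\ell\rceil$. For a square $S$ of side $R$ and a small constant $c_0$, put
\[
Z_S=R^{-4}\sum_{a\in S}|X_a-a|^2+c_0R^{-4}\sum_{a,b\in S}G_R(X_a-X_b),
\]
where each term is frozen once one of its tags is no longer at home. By \eqref{G}, $Z_S(0)\le Cc_0$, the jumps of $Z_S$ are bounded, and its drift is in absolute value at most $CR^{-4}$ times the integrand of $H_S$. Call $S$ good if $Z_S\le1/4$ throughout $[0,2t]$.

Stop $Z_S$ when it exceeds $1/4$, or when the integral defining $H_S$ reaches $c_0R^4$. Let $M_S$ be the martingale part of the stopped process. It is bounded by a constant. If $S$ is not good and $H_S<c_0R^4$, then $M_S(2t)\ge1/8$, provided that $c_0$ is small. The event $H_S\ge c_0R^4$ is rare, by Lemma \ref{home}.

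If $3S_1,\dots,3S_k$ are disjoint, the martingales $M_{S_i}$ have no common jumps. The Burkholder--Davis--Gundy inequalities then give $\|\sum_iM_{S_i}(2t)\|_q\le C_q\sqrt k$. A ball of radius $R_1=K^{1/4}\ell$ contains $k\ge cK^{1/4}$ such squares. So it is rare that a given ball of this radius contains no good square.

\emph{Step 2: traps.} Let $S$ be good and $r\le2t$. At most $R^2/4$ of its tags have left home, and at most $\s\le R^2/4$ have been erased. Hence at least $R^2/4$ tags $a$ are at home and satisfy $\sum_{b\text{ at home}}G_R(X_a-X_b)\le R^2/c_0$. Let $\pi_r$ be the empirical distribution of their positions. By \eqref{G}, it gives mass at most $C/\log(2+R/d)$ to any ball of radius $d\ge1$. Therefore
\[
\int_0^{2R_1^2}\sup_{x,r}\,p_\tau*\pi_r(x)\,d\tau\le\int_0^{2R_1^2}\frac{C\,d\tau}{(1+\tau)\log(2+R^2/(1+\tau))}\le C\log(KN).
\]
Condition on the evolution of the remaining particles. Start $Y$ within distance $R_1$ of $S$, and let $I$ be the integral of $\pi_r(\{Y\})$ over the next $2R_1^2$ units of its clock. The local limit theorem gives $\E I\ge c$. By the strong Markov property at the first meeting, $\E I\le C\log(KN)\,\P(I>0)$. So $Y$ meets a particle with probability at least $c/\log(KN)$.

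\emph{Step 3.} Fix $q\ge2$. By \eqref{crude} and \eqref{rw}, outside an event of probability $CK^{-q}$, the walk stays in $B_{K^q\ell}$ while its clock advances by $K\ell^2$. Outside a rare event, every ball of radius $R_1$ centred in this region contains a good square. The walk then makes $\lfloor K^{1/2}/2\rfloor$ trials as in Step 2. It survives all of them with probability at most $\exp(-cK^{1/2}/\log(KN))$.
\end{proof}

\begin{prop}\label{lower}
We have $\s/m_0(t)\prec1$, $A_0(t)\prec\ell^2$ and $\sup_{r\le t}|X_0(r)|\prec\ell$. For $R\ge\ell$, the total mass in $B_R$ at time $t$ is $\prec R^2$. Moreover $m_0(t)\prec\ell^2$.
\end{prop}

\begin{proof}
Put $\vartheta(K,t)=\s(t)\,\P(1\le\eta_t(0)\le\s(t)/K)$. Let $M=\s(2t)/K$ and $J=\lceil K^{\g/2}\rceil$. Consider a particle of mass at most $M$ at time $2t$. One possibility is that it contains a particle that had mass at most $M/J$ at time $t$. The density of such particles is at most $\P(1\le\eta_t(0)\le M/J)$.

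Otherwise it has at least $M/J$ tags, and each has taken part in fewer than $J$ mergers since time $t$. Each of these tags is free of mergers in one of $J$ equal subintervals of $[t,2t]$, during which its clock advances by at least $D(M)t/J\ge cK^{\g/2}\ell^2$. By Lemma \ref{free}, for large $K\ge N^\kappa$,
\[
\vartheta(K,2t)\le2\vartheta(K^{1+\g/3},t)+C_{\kappa,q}K^{-q}.
\]
We iterate this, noting that $\vartheta(K,t)=0$ when $K>\s(t)$. The result is $\vartheta(K,t)\le C_{\kappa,q}K^{-q}$. Since $\P(m_0(t)\le\s/K)\le\vartheta(K,t)$, the first claim follows.

Minkowski's inequality gives $\|A_0(t)\|_q\le CN^\kappa\int_0^tD(\s(r))dr\le CN^\kappa\ell^2$, and \eqref{rw} then bounds the displacement. The last two claims follow from Minkowski's inequality applied to $\sum_b\one\{|X_b|\le R\}$ and to $m_0\le\sum_b\one\{|b|\le|X_0|+|X_b-b|\}$.
\end{proof}

We shall often pass from one tag to all the tags in a region. Let $t\le t'$ and $R\ge\ell(t')$. Let $\mathcal P_a$ be an event determined by the path $(X_a-X_a(t),m_a)$ on $[t,t']$, in the same way for each $a$. Give each tag the weight $1/m_a(t)$, so that each particle at time $t$ has total weight one. Translation invariance, H\"older's inequality and Proposition \ref{lower} give
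\begin{equation}\label{all}
\P(\mathcal P_a\text{ holds for some }a\text{ that visits }B_R\text{ during }[t,t'])\le CN(t')\frac{R^2}{\s(t)}\,\P(\mathcal P_0)^{1/2}.
\end{equation}

\subsection{Correlations, and the mass from above}

The next lemma adapts the heat kernel comparison of \cite{No,YRH}.

\begin{lemma}\label{corr}
For distinct sites $y_1,\dots,y_k$ and $K\ge1$,
\[
\P\big(1\le\eta_t(y_j)\le K\s\text{ for all }j\big)\le C_{k,\kappa}N^\kappa(K^2/\s)^k .
\]
\end{lemma}

\begin{proof}
We first check that $\tau^2p_\tau(x)$ is nondecreasing in $\tau$. The kernel is a product of two factors $e^{-z}I_n(z)$, where $z=2\tau$ and $I_n$ is the modified Bessel function. The function $y=zI_n'/I_n$ is positive and solves $zy'=z^2+n^2-y^2$. At a point where $y=z-1$, we would have $z>1$ and $y'>1$. So $y$ never reaches $z-1$, and each $ze^{-z}I_n(z)$ is increasing.

Thus $e_r(x,m)=D(m)^2p_{D(m)(t-r)}(x)$ is nonincreasing in $m$. Consider the sum of $\prod_je_r(x_{i_j}-y_j,m_{i_j})$ over $k$-tuples of distinct particles $(x_{i_j},m_{i_j})$ at time $r$. Steps contribute a martingale to this sum, and fusions decrease it. At $r=t$, it is at least $D(K\s)^{2k}$ on the event in question. At $r=t/2$, it is at most the product over $j$ of
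\[
\sum_a\frac{e_{t/2}(X_a-y_j,m_a)}{m_a}\le\frac{CD(\s)^2}{\s\ell^2}\sum_a\Big(1+\frac\s{m_a}+\frac{|X_a-a|}\ell\Big)^C\Big(1+\frac{|a-y_j|}\ell\Big)^{-4},
\]
where we used \eqref{rw}. By Proposition \ref{lower}, this is $\prec D(\s)^2/\s$.
\end{proof}

\begin{lemma}\label{triple}
For each $q$ there is a $B$ such that the following event has probability at most $CN^{-q}$: at some time in $[tN^{-4},2t]$, a ball of radius $N^{-B}\ell$ that is centred in $B_{N^2\ell}$ contains three particles.
\end{lemma}

\begin{proof}
We may take $N$ large. Divide the time interval into slices of length $N^{-2B-10}t$. By Proposition \ref{lower}, \eqref{rw} and \eqref{all}, we may assume that every tag visiting $B_{2N^2\ell}$ has mass in $[N^{-6}\s,N^2\s]$, and moves at most $N^{-B}\ell$ in each slice. The event then forces three particles to lie in a ball of radius $2N^{-B}\ell$ at the start of some slice. By Lemma \ref{corr}, this has probability at most $N^{C-4B}$ for each slice, with $C$ independent of $B$. There are $O(N^{2B+10})$ slices.
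\end{proof}

\begin{prop}\label{upper}
We have $m_0(t)\prec\s$.
\end{prop}

\begin{proof}
Let $K=N^\kappa$, with $\kappa$ small, and let $M=K^5\s$. As $m_0\prec N\s$, it suffices to find, for each $q$, an integer $j$ such that $\P(m_0(t)>4^jM)\le CN^{-q}$. Put $t_1=tN^{-4}$, so that $\ell(t_1)^2\le\s$. Let $\tau_*$ be the first time from $t_1$ onwards at which one of the following happens:
\begin{itemize}
\item tag $0$ is outside $B_{K\ell}$;
\item a tag that has visited $B_{K\ell}$ since $t_1$ has, since $t_1$, moved by more than $K\ell$ or advanced its clock by more than $K\ell^2$;
\item three particles are close in the sense of Lemma \ref{triple}.
\end{itemize}
We set $\tau_*=t_1$ if the mass in $B_{2K\ell}$ at time $t_1$ exceeds $K^3\ell^2$. The bounds above give $\P(\tau_*\le t)\le CN^{-q'}$, where $q'$ is as large as we please if $B$ is large.

Just after a merger involving tag $0$, before $\tau_*$, every other particle is at distance at least $N^{-B}\ell/2$ from it. At most $K^3\ell^2$ tags can meet it before $\tau_*\wedge t$. By \eqref{two}, each does so with probability at most $C\log N/N$. So the mean further gain of mass is at most $K^4\s=M/K$.

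For a tag $a$, let $\tau_0$ be its first merger after $t_1$, and $\tau_{i+1}$ the first time at which $m_a\ge m_a(\tau_i)+M$. Let $\mathcal P_a$ be the event that $\tau_j\le t$ or $m_a(t_1)>M$. We have shown that $\P(\mathcal P_0)\le K^{-j}+CN^{-q'}$. By \eqref{all}, for large $j$ and $q'$, with probability $1-CN^{-q}$ no tag of the particle containing $0$ at time $t$ satisfies $\mathcal P_a$.

Trace this particle backwards, choosing the heavier parent at each merger. We arrive at a tag whose mass at most doubles at each merger. For this tag, $m_a(\tau_i)\le2\cdot4^iM$ by induction. Since $\tau_j>t$, its mass at time $t$ is at most $4^jM$.
\end{proof}

\begin{lemma}\label{local}
Fix $B$, and suppose that $K^8\le\s$. Outside a rare event, the following hold throughout $[t,2t]$.
\begin{itemize}
\item[(a)] Every tag that visits $B_{K^B\ell}$ has mass in $[\s/K,K\s]$.
\item[(b)] No such tag moves more than $K^{-3}\ell$ in a time interval of length $K^{-8}t$.
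\item[(c)] Every ball of radius $d\ge\sqrt\s$ within $B_{K^B\ell}$ holds at most $Kd^2/\s$ particles.
\end{itemize}
\end{lemma}

\begin{proof}
Part (a) follows from Propositions \ref{lower} and \ref{upper} and \eqref{all}. Given (a), a clock advances by at most $d^2/K$ in time $K^{-2}(d/\ell)^2t$. For $d\ge K$, \eqref{rw} bounds the probability of moving distance $d$ in this time by $Ce^{-c\sqrt K}$. With $d=K^{-3}\ell$, a union bound over time and \eqref{all} give (b). With $d=\sqrt\s$, the same argument reduces (c) to $K^C$ fixed times and fixed balls of radius $3\sqrt\s$. We may count only masses up to $K^{1/4}\s$. By Lemma \ref{corr}, the $k$th factorial moment of such a count is at most $CN^\kappa K^{k/2}$. So it is rare that the count exceeds $cK$.
\end{proof}

\subsection{The range of influence}

\begin{prop}\label{range}
Let $S$ be a square centred at the origin, of side at most $C\ell$. Construct $\tilde\eta$ from the same arrows as $\eta$, except that the arrows leaving sites of $S$ are replaced by independent copies. It is rare that $\eta_r(x)\ne\tilde\eta_r(x)$ for some $r\le t$ and $|x|>K\ell$.
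\end{prop}

\begin{proof}
A \emph{relay} is a lattice path that is always at a site occupied in at least one of the two systems, and that jumps only together with a particle. A new discrepancy outside $S$ can be created only by a jump from $S$ or from a discrepant site. Tracing backwards, we see that every discrepancy is joined to $S$ by a relay.

We claim that it is rare for a relay to travel from $B_\ell$ to the outside of $B_{K^{20}\ell}$ within $[t,2t]$. Such a relay follows at least $n=\lfloor K^{20}\ell/2\rfloor$ successive arrows, and this has probability at most $C\ell^2(8t)^n/n!$. If $\s<K^8$, then $t\le K^{16}\ell$, and the claim follows. This count also deals with the time interval $[0,2t_0]$.

Suppose then that $\s\ge K^8$. Let $\tau_*$ be the first time at which a conclusion of Lemma \ref{local}, with $B=21$, is seen to fail in either system. It is rare that $\tau_*\le2t$. Divide $[t,2t]$ into slices of length $K^{-8}t$, and fix one of them. We build a tree of space-time points, called nodes, and keep only those in the slice, before $\tau_*$, and in $B_{K^{20}\ell}$.

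The roots are the occupied sites at the start of the slice. There are at most $K^C$ of them. The \emph{group} of a node $(x,r)$ consists of the particles of either system at time $r$ that are joined to $x$ by a chain of particles with gaps at most $\sqrt\s/(4K)$. By (c), a group has at most $2K$ members, all within $\sqrt\s$ of $x$. We follow each particle onwards by one of its tags. For each member $i$ of the group, and each particle $j$ outside the group at time $r$, the first meeting of the trajectories of $i$ and $j$ is a child of the node.

By (b), only those $j$ within $2K^{-3}\ell$ of $i$ can give rise to a child. There are none if $2K^{-3}\ell\le\sqrt\s/(4K)$. Otherwise, by (c), there are at most $CK^3\cdot K^{-6}\ell^2/\s=CK^{-3}N$ of them. Particles at distinct sites never jump simultaneously, even if they belong to different systems. So \eqref{two} applies, and each $j$ meets $i$ with probability at most $C\log(KN)/N$. The conditional mean number of children is thus at most $CK^{-2}\log(KN)\le1/K$. It is therefore rare that any slice has a node in generation $\lceil K\rceil$.

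A relay starts on the trajectory of a root. When it leaves the trajectories of the group of its current node, it does so with a particle $j$ that has already met a member of that group. That first meeting is a child node, and $j$ belongs to its group. Consecutive nodes are at most $2\ell$ apart, and the relay is within $2\ell$ of its current node. So it travels at most $CK\ell$ in each slice, and $CK^9\ell$ in all. The claim is proved.

Now let $\ell_n=\ell(2^{-n}t)$, so that $\ell_n\le C2^{-n/4}\ell$ while $2^{-n}t\ge t_0$. Apply the claim at time $2^{-n}t$, with parameter $K_n=(K\ell/\ell_n)^{1/40}$, in each of $CK_n^{80}$ balls of radius $\ell_n$ that cover $B_{K\ell}$. The union of the exceptional events over $n$ is rare. Outside it, a relay from $S$ travels at most $C\sum_nK_n^{20}\ell_n\le C\sqrt K\,\ell$.
\end{proof}

\section{Verifying the Stosszahlansatz}\label{s3}

Fix a large time $T$. From now on, $N,\s,\ell$ are evaluated at $T$, and we measure time, mass and length in units of $T$, $\s$ and $\ell$. The symbols $\nabla$, $\Delta$ and $p_\tau$ denote the rescaled lattice objects, and $\int dx$ denotes $\ell^{-2}\sum_x$. A particle of mass $m$ again has generator $D(m)\Delta$. Put
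\[
\mu_t=\frac1N\sum_i\delta_{(x_i(t),m_i(t))},\qquad\E\mu_t=dx\otimes\nu_t(dm),\qquad n(t)=\langle1,\nu_t\rangle .
\]
Then $\langle m,\nu_t\rangle=1$. The quantities $n(t)$, $u_{\nu_t}(\la)$ and $\langle D,\nu_t\rangle$ are nonincreasing in $t$, because fusions decrease the corresponding sums. We use the parameters
\[
\delta=N^{-1/400},\qquad\delta_1=\delta^{20},\qquad\La=N^a,\qquad K=N^\kappa,
\]
where $a>0$ is small, and $\kappa>0$ is small compared with $a$. Exponents written as $C$ do not depend on $a$ or $\kappa$. We write $X\lesssim Y$ for $X\le C'\La^CY$, with $C'$ independent of $T$. Throughout, $s=t^{1/(1+\g)}$, and $W=\{t:\La^{-1}\le s\le\La\}$.

Let $\Omega_0$ be the event that, for all $t\in W$, at all times in $[t/4,2t]$, and within $B_N$:
\begin{itemize}
\item all masses lie in $[s/K,Ks/2]$, and hence in $[\La^{-2},\La^2]$;
\item every ball of radius $d\ge\La N^{-1/2}$ holds at most $KNd^2/s$ particles;
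\item no ball of radius $N^{-B}$ holds three particles.
\end{itemize}
By Lemmas \ref{triple} and \ref{local}, $\P(\Omega_0^c)\le N^{-q}$ for any given $q$, once $B$ and $T$ are large. By Proposition \ref{lower}, the sum of $1+D(m_i)$ over a ball of bounded radius has $L^q$ norm at most $N^2$. So $\Omega_0^c$ contributes negligibly to the moments of any of the smoothed quantities below. We also have $n\lesssim1$ at these times. Lemma \ref{corr} gives, for $k\le3$ and $F\ge0$,
\begin{equation}\label{kpt}
\E\sum F(x_{i_1},\dots,x_{i_k})\lesssim N^k\int F,
\end{equation}
where the sum is over distinct particles of mass at most $\La^2$.

Let $\rho(r,y)$ be the product of smooth probability densities on the scales $|r|\le\delta^2$ and $|y|\le\delta$. The smoothed empirical density is
\[
f_t(x,dm)=\iint\rho(t-r,x-y)\,\mu_r(dy,dm)\,dr .
\]
On $\Omega_0$, its total variation is at most $CK/s$. Define the signed measure $b_t(x)$ by
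\begin{equation}\label{pde}
\partial_tf=\Delta Df+Q(f,f)+b .
\end{equation}

\begin{prop}\label{stoss}
Uniformly in $t\in W$, $|x|\le N/2$ and $0<\la<\infty$,
\[
\|\one_{\Omega_0}u_b(\la)\|_4\lesssim\delta^{1/8},\qquad\|\one_{\Omega_0}u_b'(\la)\|_4\lesssim\delta^{1/8}e^{-\la/\La^2}.
\]
\end{prop}

We fix such $t$ and $x$ for the rest of the section, and put $\zeta_1=\delta_1^{-2}\zeta(\cdot/\delta_1)$.

\subsection{The corrected functional}

\begin{lemma}\label{corrector}
Let $|\vp|\le1$, and let $\psi(r,y)$ be smooth and supported in $(t/2,2t)\times B_1(x)$. Let $|\psi|_2$ bound $\psi$, $\partial_r\psi$, and the spatial derivatives of $\psi$ up to order two. Then
\[
\E\,\one_{\Omega_0}\bigg|\int\Big\{\big\langle(\partial_r\psi+D\Delta\psi)\vp,\mu_r\big\rangle+\frac1{2N^2}\sum_{i,j}\psi(r,x_i)\zeta_1(x_i-x_j)\,\beta\tilde\vp(m_i,m_j)\Big\}dr\bigg|\lesssim|\psi|_2\,\delta_1 .
\]
\end{lemma}

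\begin{proof}
Take $|\psi|_2=1$. Let $R=\delta_1\ell$ and $w(y)=G_R(\ell y)/G_R(0)$. By \eqref{G}, $G_R(0)=N+O(\log N)$. Off the origin, $\Delta w=(\zeta_1+O(\ell^{-1}\delta_1^{-3}))/G_R(0)$. The function $w_1=w+|\nabla w|$ is supported in $B_{3\delta_1}$, and satisfies
\[
\int w_1\le C\delta_1/N,\qquad\int w_1^2\le C/N .
\]
Consider
\[
U=\frac1N\sum_i\psi(r,x_i)\vp(m_i)+\frac1{2N}\sum_{i\ne j}\psi(r,x_i)\,\tilde\vp(m_i,m_j)\,w(x_i-x_j),
\]
stopped when a condition in the definition of $\Omega_0$ first fails. On $\Omega_0$, the total change of $U$ is zero. We split this change into three parts.

\emph{Fusions.} Since $w(0)=1$, the change in the first sum cancels the loss of the two terms of the second sum that are indexed by the fusing pair. For a fusion at $y$, what remains is at most $CN^{-1}\sum_jw(y-x_j)$, summed over the other particles. These are all at distance at least $N^{-B}/2$, where $w\le C\log N/N$. So $\sum_jw(y-x_j)\lesssim\delta_1^2$. The mean number of fusions in $B_2(x)$ is at most $CNn(t/2)\lesssim N$. Fusions therefore contribute $\lesssim\delta_1^2$.

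\emph{The drift.} Apply $\partial_r+\sum_iD(m_i)\Delta_{x_i}$ to $U$. The first sum gives the first term in the statement. The terms in which the Laplacian falls entirely on $w$ give the second, up to an error $\lesssim\log N/N$. The rest is $\lesssim N^{-1}\sum_{i\ne j}\one\{x_i\in B_2(x)\}w_1(x_i-x_j)$. By \eqref{kpt}, its mean is $\lesssim\delta_1$.

\emph{The martingale.} The compensated steps form a martingale whose predictable quadratic variation has rate
\[
\sum_iD(m_i)|\nabla_{x_i}U|^2\lesssim N^{-2}\sum_{i:\,x_i\in B_2(x)}\Big(1+\sum_{j\ne i}w_1(x_i-x_j)\Big)^2 .
\]
By \eqref{kpt}, the mean of this is $\lesssim N^{-2}\big(N+N^2\int w_1^2+N^3(\int w_1)^2\big)\lesssim1/N$.
\end{proof}

Take $\vp=1$, and let $\psi$ be a spatial bump times a function of time that equals one on $[t-\delta,t+\delta]$ and vanishes off $[t-2\delta,t+2\delta]$. The pair term is $\lesssim\delta$ on $\Omega_0$, and the term with $\Delta\psi$ has mean zero. Since $n$ is monotone, we obtain
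\begin{equation}\label{few}
n(t-\delta)-n(t+\delta)\lesssim\delta .
\end{equation}

\subsection{Factorizing the pair term}

For $\vp$ supported in $[\La^{-2},\La^2]$, put
\[
\Psi_\vp=\int\vp(m)\,p_{D(m)\delta}(x-y)\,\mu_{t-\delta}(dy,dm).
\]

\begin{lemma}\label{reg}
Let $\vp$ be as above, with $|\vp|\le1$. Let $k$ be either $\zeta_1$ or the spatial factor of $\rho$. If $|r-t|\le\delta^2$ and $|y-x|\le2\delta$, then
\[
\E\big|\langle\vp\,k(y-\cdot),\mu_r\rangle-\Psi_\vp\big|\lesssim\delta^{1/2}.
\]
\end{lemma}

\begin{proof}
For $r'\in[t-\delta,r]$, integrate $J_{r'}=\vp(m)\,(p_{D(m)(r-r')}*k)(y-\cdot)$ against $\mu_{r'}$. Steps contribute a martingale, whose variance is $\lesssim N^{-1}\delta_1^{-4}$. A fusion at $y'$ changes the integral by at most $3N^{-1}\sup_m|J_{r'}(y',m)|$. The integral of this supremum over $y'$ is $\lesssim1$, by the monotonicity of $\tau^2p_\tau$. So translation invariance and \eqref{few} bound the mean contribution of fusions by $\lesssim\delta$. Finally, the bounds on $\nabla p$ and $\Delta p$ show that, for each $m$, the function $J_{t-\delta}$ differs from $\vp(m)p_{D(m)\delta}(x-\cdot)$ by $\lesssim\delta^{1/2}$ in $L^1$.
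\end{proof}

\begin{proof}[Proof of Proposition \ref{stoss}]
Take $\psi(r,y)=\rho(t-r,x-y)$, so that $|\psi|_2\le C\delta^{-6}$, and take $\vp=h_\la$. By Lemma \ref{corrector}, $\langle\vp,\partial_tf-\Delta Df\rangle$ equals the pair term, up to an error that is $\lesssim\delta^{14}$ in $L^1(\Omega_0)$. On $\Omega_0$ this error is also $\lesssim\delta^{-2}$ pointwise. So it is $\lesssim\delta^2$ in $L^4(\Omega_0)$.

The function $\beta\tilde\vp$ is a sum of two products $\vp_1(m)\vp_2(m')$. Their factors are $\lesssim1$ on $[\La^{-2},\La^2]$, and on $\Omega_0$ we may set them to zero elsewhere. Each product contributes one half of
\[
\iint\psi(r,y)\,\vp_1(m)\,Z(r,y)\,\mu_r(dy,dm)\,dr,\qquad Z(r,y)=\langle\vp_2\,\zeta_1(y-\cdot),\mu_r\rangle .
\]
On $\Omega_0$, we have $|Z|\lesssim1$, and $Z$ has Lipschitz constant $\lesssim1/\delta_1$ in $y$. Moreover, each square of side $\La N^{-1/2}$ has $\mu_r$-measure $\lesssim$ its area. Replacing $Z$ by $\Psi_{\vp_2}$ therefore makes an error
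\[
\lesssim\delta^{-4}\int_{|r-t|\le\delta^2}\int_{|y-x|\le2\delta}|Z-\Psi_{\vp_2}|\,dy\,dr+N^{-1/2}/\delta_1 .
\]
Its mean is $\lesssim\delta^{1/2}$, by Lemma \ref{reg}. The same lemma allows us to replace $\Psi_{\vp_2}$ by $\langle\vp_2,f_t(x)\rangle$. We are left with $\langle\vp_1,f_t(x)\rangle\langle\vp_2,f_t(x)\rangle$.

So the pair term differs from $\langle\vp,Q(f,f)\rangle$ by $\lesssim\delta^{1/2}$ in $L^1(\Omega_0)$. Both are $\lesssim1$ on $\Omega_0$, and hence the difference is $\lesssim\delta^{1/8}$ in $L^4(\Omega_0)$.

For $u_b'$, repeat the argument with $\vp=me^{-\la m}$. On the relevant masses, $|\vp|\lesssim e^{-\la/\La^2}$. The function $\beta\tilde\vp$ is now a sum of four products, each with one factor that obeys this bound.
\end{proof}

\section{Bounding the variance}\label{s4}

Put $\alpha=(1-\g)/2$. The aim of this section is the next estimate, from which Theorem \ref{main} will follow.

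\begin{prop}\label{var}
There is a $C_1$ such that, for large $T$, all $\la>0$, and all $t\in W$ with $s\ge K^{C_1}/\La$,
\[
s^2\Var u_{f_t(0)}(\la)+t^2\Var v_{f_t(0)}(\la)\le K^C(\La s)^{-2\alpha}.
\]
\end{prop}

\subsection{Bounds on functionals of a signed measure}

Write $[g]=\sup_\la(|u_g(\la)|+|v_g(\la)|)$ and $\|g\|_{L^2}^2=\int\|g(x)\|^2dx$. By \eqref{Q} and \eqref{norm},
\begin{equation}\label{bil}
\|Q(f,g)\|\le[g]\big(\|f\|+\|Df\|\big)+[f]\big(\|g\|+\|Dg\|\big).
\end{equation}

\begin{lemma}\label{smooth}
Consider signed measures supported in $[1/K,K]$, with total variation at most $N^C$. For large $N$, any such $g$ satisfies
\[
\|Dg\|+[g]\le K^C\|g\|+N^{-1}.
\]
Suppose that $g_r(x)$ and $S_r(x)$ are such measures, that they vanish for $|x|>N$, and that $\partial_rg=\Delta Dg+S$ for $r\in[\frac12,1]$. Then, whatever the lattice spacing in $(0,1]$,
\[
\sup_x\,[g_1(x)]\le K^C\Big(\|g_{1/2}\|_{L^2}+\int_{1/2}^1(1-r)^{-1/2}\|S_r\|_{L^2}\,dr\Big)+N^{-1}.
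\]
\end{lemma}

\begin{proof}
We have $|u_g'(\la)|\le N^Ce^{-\la/K}$, so the range $\la>K^2$ contributes at most $N^Ce^{-K/2}$ to each of the norms below. The identity
\[
v_g'(\la)=\frac{\la^\g}{\Gamma(\g)}\int_1^\infty(r-1)^{\g-1}u_g'(\la r)\,dr
\]
and Minkowski's inequality give $\|Dg\|^2\le C\int\la^{2\g}(u_g')^2\omega\,d\la$. This proves the bound on $\|Dg\|$.

Next, let $m_0=K^{-2}$ and $\|g\|_*^2=\int e^{2m_0\la}(u_g')^2d\la$. Then $\|g\|_*\le K^C\|g\|+N^Ce^{-K/2}$. Suppose that $F$ belongs to the Hardy space of the half-plane $\{\operatorname{Re}m>m_0\}$. By the Paley--Wiener theorem, $F(m)=\int_0^\infty A(\la)e^{-\la m}d\la$ for some $A$. Then $\langle mF,g\rangle=\int Au_g'\,d\la$, and Cauchy--Schwarz gives
\[
|\langle mF,g\rangle|^2\le\frac{\|g\|_*^2}{2\pi}\int_\R|F(m_0+iy)|^2dy .
\]
Let $\vp$ be $h_\la$ or $Dh_\la$. On the half-plane, $|\vp|\le2K^2$ and $\operatorname{Re}D(m)\ge c|m|^{-\g}$. Taking $F=\vp/m$ proves the bound on $[g]$.

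Let $e(\xi)\ge c|\xi|^2$ be the symbol of $-\Delta$. Apply the last display to the spatial Fourier transform of $g$, with $F=m^{-1}\vp\,e^{-\tau e(\xi)D}$. By Cauchy--Schwarz in $\xi$ and Plancherel's theorem,
\[
|\langle\vp,e^{\tau D\Delta}g\rangle(x)|^2\le K^C\int\|g(x')\|_*^2\,dx'\iint|m|^{-2}e^{-c\tau|\xi|^2|m|^{-\g}}d\xi\,dy,
\]
where $m=m_0+iy$. The double integral is $C\tau^{-1}\int|m|^{\g-2}dy\le K^C/\tau$, since $\g<1$. Duhamel's formula completes the proof.
\end{proof}

To use this lemma at time $t$, we divide masses, lengths and times by $s$, $\sqrt s$ and $t$, and multiply measures by $s$. This preserves the form of \eqref{pde}. It multiplies $\|\cdot\|_{L^2}$ by $s^{-\alpha}$, and turns $[g]$ into $[g]_t=\sup_\la(s|u_g|+t|v_g|)$.

\subsection{Resampling the cells}

\begin{proof}[Proof of Proposition \ref{var}]
Partition the lattice into square cells of side $\La^{-1/2}$, rounded up to a multiple of the spacing. Index them by their centres $z$. Let $f^z$ and $b^z$ belong to the system in which all the arrows leaving cell $z$ have been resampled, and put $g^z=f^z-f$. The Efron--Stein inequality \cite{ES} gives
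\begin{equation}\label{es}
\Var u_{f_t(0)}(\la)\le\tfrac12\sum_z\E\,u_{g^z_t(0)}(\la)^2,
\end{equation}
and likewise for $v$. If $|z|>\La^2$, Proposition \ref{range} gives $\P(g_t^z(0)\ne0)\le C_q|z|^{-q}$ for every $q$. These cells contribute at most $N^{-1}$. From now on, $z$ ranges over the remaining cells, whose number is $\lesssim1$.

Let $\Omega_1$ be the event that:
\begin{itemize}
\item $\Omega_0$ holds for the original system and for each resampled one;
\item for all $t\in W$ and all $z$, the field $g_t^z$ vanishes at distances greater than $K\sqrt s$ from $z$;
\item $\sum_z(\int_W\|b_t^z-b_t\|_{L^2}^4dt)^{1/4}\le\delta^{1/16}$.
\end{itemize}
The first two conditions fail with probability at most $N^{-q}$, for any given $q$. When they hold, $b^z-b$ is supported in $B_{2\La^2}$, and the terms in \eqref{es} are $\lesssim1$. By Proposition \ref{stoss}, the third then fails with probability $\lesssim\delta^{1/4}$. So $\Omega_1^c$ contributes $\lesssim\delta^{1/4}$ to \eqref{es}.

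The rest of the argument is deterministic, on $\Omega_1$. We write $\varepsilon$ for errors that are $\lesssim\delta^{1/16}$, and choose $a$ so small that these are at most $\La^{-10}$.

\emph{Step 1: one cell.} By \eqref{pde},
\[
\partial_tg^z=\Delta Dg^z+Q(f+f^z,g^z)+b^z-b .
\]
Take the inner product with $g^z$ and sum by parts. By Proposition \ref{diss}, the first two terms on the right contribute nonpositively. At the left endpoint of $W$, where $s=1/\La$, the field $g^z$ is supported on an area $CK^2s$, and $\|g^z(x)\|\le K^Cs^{-\g/2}$. Hence
\begin{equation}\label{onecell}
\|g_t^z\|_{L^2}\le K^C\La^{-\alpha}\qquad\text{for all }t\in W .
\end{equation}

\emph{Step 2: all cells.} For real numbers $\xi_z$ with $\sum\xi_z^2\le1$, put $g^\xi=\sum\xi_zg^z$ and $q^\xi=\sum\xi_zQ(g^z,g^z)$. Then
\begin{equation}\label{lin}
\partial_tg^\xi=\Delta Dg^\xi+2Q(f,g^\xi)+q^\xi+\sum\xi_z(b^z-b).
\end{equation}
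Define
\[
\mathcal N(t)=\sup_\xi\|g_t^\xi\|_{L^2},\qquad\mathcal S(t)=t\sup_\xi\|q_t^\xi\|_{L^2},\qquad\mathcal T(t)=\sup_{\xi,x}\,[g_t^\xi(x)]_t .
\]
By duality, for all $x$ and $\la$,
\begin{equation}\label{dual}
s^2\sum_zu_{g^z}^2\le\mathcal T^2,\qquad t^2\sum_zv_{g^z}^2\le\mathcal T^2 .
\end{equation}

We derive three inequalities. First, Proposition \ref{diss} applied to \eqref{lin} gives, for $t'<t$,
\begin{equation}\label{i1}
\mathcal N(t)\le\mathcal N(t')+\int_{t'}^t\mathcal S(r)\,\frac{dr}r+\varepsilon .
\end{equation}
Second, $u_{q^\xi}'=-\sum\xi_z(u_{g^z}'v_{g^z}+u_{g^z}v_{g^z}')$. By Cauchy--Schwarz in $z$ and \eqref{dual},
\[
t^2\|q^\xi(x)\|^2\le2\mathcal T^2\sum_z\xi_z^2\big(\|g^z(x)\|^2+s^{2\g}\|Dg^z(x)\|^2\big).
\]
Lemma \ref{smooth} and \eqref{onecell} now give
\begin{equation}\label{i2}
\mathcal S(t)\le K^C\La^{-\alpha}\,\mathcal T(t)+\varepsilon .
\end{equation}
Third, we have $t\|Q(f,g^\xi)\|\le K^C\|g^\xi\|+\varepsilon$, by \eqref{bil}, Lemma \ref{smooth} and the pointwise bound on $f$. So the second part of Lemma \ref{smooth}, applied to \eqref{lin}, gives
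\begin{equation}\label{i3}
\mathcal T(t)\le K^Cs^{-\alpha}\sup_{[t/2,t]}(\mathcal N+\mathcal S)+\varepsilon\qquad\text{if }[t/2,t]\subset W .
\end{equation}

\emph{Step 3: closing the estimates.} Let $\mathcal M$ be the supremum of $\mathcal N+\mathcal S$ over those $t\in W$ with $t\ge t_1/2$, where $t_1$ is the time at which $s=K^{C_1}/\La$. By \eqref{i2} and \eqref{i3}, for $t\ge t_1$,
\[
\mathcal S(t)\le K^C(\La s)^{-\alpha}\mathcal M+\varepsilon .
\]
Since $\alpha>0$, we can choose $C_1$ so that $K^C(\La s)^{-\alpha}\le1/K$ at $t=t_1$. Then \eqref{i1} gives $\mathcal N(t)+\mathcal S(t)\le\mathcal N(t_1)+C\mathcal M/K+\varepsilon$ for $t\ge t_1$.

For $t\in[t_1/2,t_1]$, each site lies in the support of at most $K^C$ of the fields $g^z$. So $\mathcal T\le K^C$ there, and $\mathcal N+\mathcal S\le K^C\La^{-\alpha}$ by \eqref{onecell} and \eqref{i2}. Hence $\mathcal M\le K^C\La^{-\alpha}$. Now \eqref{i3} gives $\mathcal T(t)\le K^C(\La s)^{-\alpha}$ for $t\ge t_1$. With \eqref{es} and \eqref{dual}, this proves the proposition.
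\end{proof}

\subsection{Passing to the limit}

We call a measurable family $(\phi_t)_{t>0}$ of finite measures on $(0,\infty)$ a \emph{solution from dust} if $\langle m,\phi_t\rangle=1$ and $\langle1,\phi_t\rangle\le Ct^{-1/(1+\g)}$ for all $t$, and
\begin{equation}\label{dust}
u_{\phi_t}(\la)=\la\exp\Big(-\int_0^tv_{\phi_r}(\la)\,dr\Big).
\end{equation}
Theorem \ref{unique} below shows that there is at most one.

\begin{proof}[Proof of Theorem \ref{main}]
Let $\bar\nu_t=\E f_t(0)$, which is an average of $\nu_r$ over $|r-t|\le\delta^2$. Let $\bar u,\bar v$ be its transforms, $\bar n=\langle1,\bar\nu\rangle$ and $\bar d=\langle D,\bar\nu\rangle$. Let $t_2$ be the time at which $s=s_2:=\La^{-\alpha/4}$. Take expectations in \eqref{pde}. The Laplacian drops out, by translation invariance. By Propositions \ref{stoss} and \ref{var}, if $\kappa$ is small enough,
\begin{equation}\label{ode}
\partial_t\bar u=-\bar u\bar v+O(N^{-c}),
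\end{equation}
uniformly in $\la$ and in $t\in W$ with $t\ge t_2$. By Proposition \ref{upper}, $0\le\la-\bar u_{t_2}(\la)\le\la^2Ks_2\to0$.

We check tightness as $T\to\infty$, for $t$ in compact subsets of $(0,\infty)$. Letting $\la\to\infty$ in \eqref{ode} gives $\partial_t\bar n=-\bar n\bar d+O(N^{-c})$. Since $\bar\nu$ has unit mass, Jensen's inequality gives $\bar d\ge\bar n^{1+\g}$. Hence $\bar n(t)\le C(t-t_2)^{-1/(1+\g)}$. Next,
\[
\bar v\le\la\langle m^{1-\g},\bar\nu\rangle\le\la\bar n^\g\le C\la(t-t_2)^{-\g/(1+\g)},
\]
which is integrable in time. So $\bar u_t(\la)\ge\la-C\la^2s-o(1)$. This shows that no mass escapes to infinity, and that $\bar n$ is bounded below. As $\bar n$ and $\bar d$ are nonincreasing, $\frac t2\bar n(t)\bar d(t)\le\bar n(t/2)+o(1)$. So $\bar d$ is bounded, and no particles escape to $m=0$. Thus the measures $(1+m)\bar\nu_t$ are tight on $(0,\infty)$. By monotonicity in time, so are the measures $(1+m)\nu_1$.

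The functions $\bar u(\la)$ are equicontinuous in $t$. Along a subsequence, therefore, $\bar\nu_t$ converges for each $t>0$ to a measure $\phi_t$. Dominated convergence in \eqref{ode} gives $u_{\phi_t}=\la-\int_0^tu_{\phi_r}v_{\phi_r}dr$. So $\phi$ is a solution from dust. By Theorem \ref{unique} it is the only one, and the whole family converges.

For $k>0$, the transforms $k\,u_{\phi_{k^{1+\g}t}}(\la/k)$ also define a solution from dust. Hence $u_{\phi_t}(\la)=s^{-1}u_\Phi(s\la)$, where $\Phi=\phi_1$. Substituting this in $\partial_tu=-uv$ gives \eqref{profile}. Conversely, the same formula turns any finite solution of \eqref{profile} with unit mass into a solution from dust. This proves the first assertion.

By Proposition \ref{var}, $u_{f_1(x)}(\la)\to u_\Phi(\la)$ in $L^2$, uniformly in $x$ by translation invariance. Lemma \ref{reg} allows us to remove the average over time from $f_1$. The average over space may be removed after integrating against $\psi$, which is uniformly continuous. Therefore $\langle\psi h_\la,\mu_1\rangle\to u_\Phi(\la)\int\psi$ in $L^1$. Every function in $C_c((0,\infty))$ is a uniform limit of linear combinations of the $h_\la$. This and the tightness of $(1+m)\nu_1$ extend the convergence to all $\vp$ in the statement.
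\end{proof}

\section{The coagulation equation}\label{s5}

This section has two purposes. We prove Proposition \ref{diss}, and we establish the following theorem.

\begin{theorem}\label{unique}
There is at most one solution from dust.
\end{theorem}

\begin{proof}[Proof of Proposition \ref{diss}]
Write $u=u_g$ and $v=v_g$.

\emph{Step 1.} Define $\partial^\g\phi(\la)=\frac\g{\Gamma(1-\g)}\int_0^\infty(\phi(\la)-\phi(\la+y))y^{-1-\g}dy$. Then $\partial^\g e^{-\la z}=z^\g e^{-\la z}$, so that $u'=\partial^\g v'$. The inequality $\phi\,\partial^\g\phi\ge\frac12\partial^\g(\phi^2)$ holds pointwise, as in \cite{CC}. Let $V\ge0$ be a function with Laplace transform $\hat V$, and suppose that $z^\g\hat V(z)$ is the Laplace transform of a positive measure $\pi$. As $(v')^2$ is a signed mixture of exponentials,
\begin{equation}\label{cc}
\int Vu'v'\,d\la\ge\frac12\int V\,\partial^\g\big((v')^2\big)\,d\la=\frac12\int(v')^2d\pi .
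\end{equation}
For $V=\omega$, we have $\pi=\delta_0$. This proves that $(g,Dg)\ge0$.

\emph{Step 2.} By linearity and scaling, it suffices to prove the second inequality for $f=\delta_1$. Put $h=1-e^{-\la}$ and $w=\omega e^{-\la}$. By \eqref{Q},
\[
-2(g,Q(\delta_1,g))=\int\omega h\,(u')^2+\int\omega h\,u'v'+\int w\,uu'+\int w\,u'v .
\]
The third integral is nonnegative, by parts, since $w$ is decreasing. For the second, we use \eqref{cc} with $V=\omega h$. Then
\[
\hat\pi(z)=1-\Big(1-\frac1{1+z}\Big)^\g=\sum_{n\ge1}c_n(1+z)^{-n},\qquad c_n\ge0,\quad\sum c_n=1 .
\]
So $\pi$ has a probability density $k$ for which $e^\la k(\la)$ is nondecreasing. The second integral is at least $E/2$, where $E=\int(v')^2k$.

For the fourth integral, write $D(m)=D(m)\hat\pi(m)+(1+m)^{-\g}$, and correspondingly $v=v_0+v_1$.

\emph{Step 3: the term $v_0$.} We have $v_0'(\la)=\int v'(\la+y)k(y)dy$ and $k(y)\le e^\la k(\la+y)$. By Jensen's inequality, $v_0'(\la)^2\le e^\la E$. Hence $v_0(\la)^2\le\la(e^\la-1)E$. Completing the square,
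\[
\int\omega h\,(u')^2+\int w\,u'v_0\ge-\frac14\int\frac{\omega e^{-2\la}}h\,v_0^2\ge-\frac E4\int\omega\la e^{-\la}=-\frac{\g E}4 .
\]
This is absorbed by $E/2$.

\emph{Step 4: the term $v_1$.} It remains to show that $\int wu'v_1\ge0$. Since
\[
(1+m)^{-\g}=\frac{\sin\pi\g}\pi\int_1^\infty\frac{(c-1)^{-\g}}{m+c}\,dc,
\]
we may replace $v_1$ by $y=\langle h_\la/(m+c),g\rangle$, with $c\ge1$. Then $u'=cy'-y''$ and $y=O(\la)$ at the origin. Integrating by parts,
\[
\int w\,u'y=\int w\,(y')^2-\frac12\int(cw'+w'')\,y^2 .
\]
Expanding $\int w(y'-y/\la)^2\ge0$ gives $\int w(y')^2\ge-\int w'y^2/\la$. Since $w'<0$ and $c\ge1$, we conclude that
\[
\int w\,u'y\ge-\int\Big(\frac{w'}\la+\frac{w'+w''}2\Big)y^2=\int\Big(\frac{1+\g}{2\la}+\frac{\g(1-\g)}{2\la^2}\Big)w\,y^2\ge0 .\qedhere
\]
\end{proof}

For Theorem \ref{unique}, we use the logarithmic change of variables by which Gallay and Mielke \cite{GM} linearized a model of coarsening. Our equation does not become linear, but it becomes contractive. For a probability density $F$ on $(0,\infty)$, let
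\[
H=\sum_{k\ge1}\frac1kF^{*k},\qquad G=H-F .
\]
These functions are integrable on bounded intervals.

\begin{lemma}\label{renewal}
For any two probability densities $F,\tilde F$ and any $M<\infty$,
\[
\int_0^M|G-\tilde G|\le\int_0^M|H-\tilde H| .
\]
\end{lemma}

\begin{proof}
We first prove the analogue for sequences $F_1,\dots,F_M\ge0$ with sum at most one. Call such sequences admissible. As formal power series, $F=1-e^{-H}$. So $G_m$ depends only on $H_1,\dots,H_{m-1}$, and $\partial G_m/\partial H_k=F_{m-k}$ for $m>k$.

Suppose that we lower $H_k$ at unit rate, keeping the other coordinates of $H$ fixed. Then $F_k$ falls at unit rate, each $F_m$ with $m>k$ rises at rate $F_{m-k}$, and the earlier coordinates do not change. As long as $F_k\ge0$, the sequence stays admissible, and $G$ moves in $\ell^1$ at speed at most one.

For $k=1,\dots,M$ in turn, lower the larger of $H_k$ and $\tilde H_k$ until it equals the smaller. At stage $k$, the two sequences agree below $k$, so that $G_k=\tilde G_k$. The larger of $F_k$ and $\tilde F_k$ thus falls exactly to the smaller, and admissibility is preserved. At the end the two sequences coincide, and $G$ and $\tilde G$ have together moved by at most $\sum_k|H_k-\tilde H_k|$. This proves the discrete inequality.

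For densities, round the masses up to multiples of $M/n$. The $k$th convolution power of the rounded law, spread uniformly over the cells, converges to $F^{*k}$ in $L^1$ as $n\to\infty$. Its mass on $[0,M]$ is at most $\int_0^MF^{*k}$, which is summable in $k$. So we may pass to the limit.
\end{proof}

\begin{proof}[Proof of Theorem \ref{unique}]
Let $\phi$ be a solution from dust. Put $n=\langle1,\phi_t\rangle$ and $F=\phi_t/n$. Use the time variable $\tau=\int_0^tn\,dr$, which is finite because $\g>0$. Let $\Theta_\tau=\int_0^\tau F\,d\tau'=\int_0^t\phi_r\,dr$.

The Laplace transform of the measure $H=\sum_kF^{*k}/k$ is $-\log(u_{\phi_t}/n)$. Differentiating in $\la$ and using \eqref{dust}, we find that
\[
\int me^{-\la m}H(dm)=\frac1\la-\int mD(m)e^{-\la m}\,\Theta(dm).
\]
That is, $H(dm)=dm/m-D\Theta(dm)$. In particular $F\le H$ has a density.

For two solutions compared at the same value of $\tau$, we therefore have
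\[
\partial_\tau(\Theta-\tilde\Theta)=(H-\tilde H)-(G-\tilde G),\qquad H-\tilde H=-D\,(\Theta-\tilde\Theta).
\]
Multiply the first identity by the sign of $\Theta-\tilde\Theta$, and use Lemma \ref{renewal}:
\[
\frac d{d\tau}\int_0^M|\Theta-\tilde\Theta|\le-\int_0^M|H-\tilde H|+\int_0^M|G-\tilde G|\le0 .
\]
Both $\Theta$ and $\tilde\Theta$ vanish at $\tau=0$, so they coincide. Hence $H=\tilde H$, and $F=\tilde F$, as functions of $\tau$. Finally, $1/n$ is the mean of $F$, and $t=\int_0^\tau d\tau'/n$. So $\phi=\tilde\phi$.
\end{proof}

\end{document}
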